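\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation*}{Notation}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fpb}{\bar{\mathfrak p}}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
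\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\triv}{\mathbf 1}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Eis}{Eis}

\begin{document}
\title{On congruences refining Kuroda's class number formula\\ in multiquadratic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F/k$ be a multiquadratic extension of number fields. The equivariant Tamagawa number
conjecture at $s=0$ predicts $2$-adic congruences between the class numbers and the signed
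regulators of the intermediate fields, which the Brauer--Kuroda relations do not see. We prove the
conjecture for all such $F/k$, with arbitrary ramification, when $k$ contains an imaginary
quadratic field in which $2$ splits. We deduce that over every number field $k$ it holds for
$F=k(\sqrt a,\sqrt{p_1},\ldots,\sqrt{p_m})$, where $a\in k^\times$ is arbitrary and the $p_i$ are
primes congruent to $1$ modulo $8$. The conjectures of Rubin--Stark and of Chinburg follow for these
extensions. Our main tools are a $2$-adic class number formula and a method of factorising it
according to characters.
\end{abstract}
\tableofcontents

\section{Introduction}
The study of class numbers in biquadratic extensions goes back to Dirichlet's work \cite{Dir} on the
fields $\bQ(\sqrt d,\sqrt{-1})$. Kuroda \cite{Kur} and Lemmermeyer \cite{Lem} extended his formula
to arbitrary base fields, and Bartel \cite{Bar} obtained its counterpart for dihedral extensions of
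degree twice an odd number. All these formulae have the same source, identified by Brauer
\cite{Bra} and Kuroda. An isomorphism between permutation representations of a Galois group gives an
identity between zeta functions, and hence between class numbers and regulators. Such an identity
only involves absolute values of regulators, and it cannot distinguish between unit lattices in the
same genus \cite[\S4]{Bar}.

Representations that are not isomorphic may still be congruent. For example, two quadratic
characters satisfy $1+\chi_1\chi_2\equiv\chi_1+\chi_2 \pmod 4$. One expects the class number formulae
to inherit such congruences. To a quadratic character $\chi$ of $G=\Gal(F/k)$ one attaches a $2$-adic
unit $A(\chi)$, the quotient of the leading term of its $L$-function at $0$ by a signed regulator.
It is essentially a class number divided by a unit index; see Definition \ref{defn:A}. If $F/k$ is
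multiquadratic, then the prediction is that
\begin{equation}\label{eq:cong}
A\bigl((1-\chi_1)\cdots(1-\chi_j)\bigr)\equiv 1\pmod{2^j}
\end{equation}
for all characters $\chi_1,\ldots,\chi_j$ of $G$, where $A$ is extended multiplicatively to virtual
characters. This is equivalent to the equivariant Tamagawa number conjecture of Burns and Flach
\cite{BF} for the pair $(h^0(\operatorname{Spec}F),\bZ[G])$, which we call the \emph{ETNC for $F/k$}.
It implies the Rubin--Stark conjecture \cite{Rub}, and also Chinburg's conjecture \cite{Chi}, which
describes the position of the unit lattice within its genus.

For quadratic extensions (\ref{eq:cong}) is vacuous, and the ETNC follows from the class number
formula. The main results beyond this are the following.
\begin{thm*}[\cite{BG}, \cite{Fla}]
The ETNC holds for $F/k$ if $F$ is abelian over $\bQ$.
\end{thm*}
\begin{thm*}[\cite{Ble}, \cite{BH}]
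If $F$ is abelian over an imaginary quadratic subfield of $k$ in which $p$ splits, then the $p$-part
of the ETNC holds for $F/k$.
\end{thm*}
\begin{thm*}[\cite{DKS}, see also \cite{BBDS}]
If $F$ is an abelian CM extension of a totally real field $k$, then the minus part of the ETNC holds
for $F/k$.
\end{thm*}
Much less is known over a general base field. Cases of the conjectures of Stark and Rubin for
multiquadratic extensions are proved in \cite{DST} and \cite{Mac}. Buckingham \cite{Buc} showed that
for certain biquadratic extensions Rubin's conjecture implies the ETNC. Johnston and Nickel \cite{JN}
proved parts of the ETNC for some non-abelian groups, at primes at which it reduces to known
statements. Our first theorem makes no assumption on the base field.

\begin{thm}\label{thm:any}
Let $k$ be a number field, let $a\in k^\times$, and let $p_1,\ldots,p_m$ be primes congruent to $1$
modulo $8$. Then the ETNC holds for
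\[k(\sqrt a,\sqrt{p_1},\ldots,\sqrt{p_m})/k.\]
If $k$ is totally imaginary, then the $p_i$ may be replaced by arbitrary integers congruent to $1$
modulo $8$, of either sign.
\end{thm}

We deduce it from a second theorem, which makes no assumption on the extension.

\begin{thm}\label{thm:k0}
Let $k$ be a number field that contains an imaginary quadratic field in which $2$ splits. Then the
ETNC holds for every multiquadratic extension of $k$.
\end{thm}

Here $k$ need not be Galois or soluble over the imaginary quadratic field, the ramification above $2$
is unrestricted, and we assume neither Leopoldt's conjecture nor the vanishing of a $\mu$-invariant.
We do not prove (\ref{eq:cong}) for all multiquadratic extensions of all number fields, and we say
nothing about the analogous congruences at odd primes in dihedral extensions.

The paper is organised as follows. In section \ref{sec:alg} we define $A(\chi)$ and attach a $2$-adic
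determinant $f$ to any field $M$ that contains a suitable imaginary quadratic field $k_0$.

In section \ref{sec:an} we construct its analytic counterpart $\theta$. We prove that the leading
term of $\theta$ at the trivial character is the class number times a signed regulator, up to a
local constant. Functions like $\theta$ were constructed by Colmez--Schneps \cite{CS} and in general
by Kings--Sprang \cite{KS}, see also \cite{BCG}, and our construction is a variant of the coherent
Eisenstein class of \cite{KS}. The leading term formula combines features of Colmez's residue formula
\cite{Col} for totally real fields and of Gross's refined class number formula \cite{Gro}, which was
proved by Hirose \cite{Hir}. The local cocycles in its proof are those of Spie\ss\ \cite{Spi} and
Dasgupta--Spie\ss\ \cite{DS}.

In section \ref{sec:fac} we show that $\theta/f$ is a unit along a $\bZ_2$-extension. This is a main
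conjecture of Iwasawa theory for $M$, and no Euler system over $M$ is available to prove it. Like a
Brauer--Kuroda relation, our class number formula only controls products over Galois conjugate
characters. However, after differentiating at auxiliary primes it becomes an identity between products
of \emph{polynomials}, and unique factorisation separates the characters. The remaining ambiguity is
removed by elliptic units, together with Stark's argument \cite{Sta} on simple zeros of zeta
functions. The auxiliary primes are chosen as in the theory of Kolyvagin systems \cite{MR}, and are
organised into ultraprimes as in \cite{Swe}. The final passage from integrality to a unit is in the
spirit of \cite{BBDS}.

In section \ref{sec:main} we deduce that the truth of the ETNC only depends on the completions of $F$
above one prime of $k_0$ dividing $2$. Since there are two such primes, this gives Theorem
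\ref{thm:k0}. Theorem \ref{thm:any} then follows by means of Brauer--Kuroda relations in dihedral
extensions of degree $8$. The last section contains consequences and examples.

\begin{notation*}
Throughout, $S$ and $T$ are disjoint non-empty finite sets of \emph{finite} primes of a number field,
and the same letters denote the primes above them in extensions. The residue characteristics of the
primes in $T$ are odd and unramified in all fields under consideration. For a number field $M$ we use
the following notation.

\smallskip\noindent
\begin{tabular}{ l l }
$G_M$ & the absolute Galois group of $M$.\\
$U_M$ & the torsion-free group of $S$-units of $M$ that are $1$ modulo the primes in $T$.\\
$\Cl_{S,T}(M)$ & the ray class group modulo $T$ of the $S$-integers of $M$, of order $h_{S,T}(M)$.\\
$Y_M$ & the free abelian group on the infinite places of $M$.\\
$X_M$ & the group of divisors of degree $0$ supported on $S$ and the infinite places.\\
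$X_{M,S}$ & the subgroup of $X_M$ of divisors supported on $S$.\\
$\lambda$ & the map $U_M\to\bR\otimes X_M$, $u\mapsto-\sum_v\log\|u\|_v\cdot v$.\\
$\rec_v$ & the local reciprocity map, sending uniformisers to arithmetic Frobenii $\Fr_v$.
\end{tabular}

\smallskip\noindent
We write $L^*_{S,T}(\chi)$ and $\zeta^*_{S,T}(M)$ for the leading terms at $0$ of the $S$-truncated,
$T$-modified $L$-functions and zeta functions, as in \cite{Gro}. We fix an isomorphism
$\bC\cong\bC_2$, and denote by $W$ the ring of integers of the completed maximal unramified extension
of $\bQ_2$.
\end{notation*}

\section{Class numbers and signed regulators}\label{sec:alg}
In this section we express the ETNC in the form (\ref{eq:cong}) and introduce the algebraic side of
the $2$-adic theory.

\subsection{The conjecture as a family of congruences}
Let $F/k$ be a Galois extension with group $G$, unramified at the finite primes outside $S$. The
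Weil-\'etale cohomology of $\mathbb G_m$ \cite[\S2]{BKS}, tensored with $\bZ_2$, is represented by an
endomorphism $\phi$ of a finitely generated free $\bZ_2[G]$-module $P$, with
\[\ker\phi=\bZ_2\otimes U_F,\qquad
0\to\bZ_2\otimes\Cl_{S,T}(F)\to\coker\phi\to\bZ_2\otimes X_F\to0.\]
When the class group is trivial, this is a Tate sequence. On the invariants of a subgroup $H$, the map
$\phi$ induces the corresponding map for $F^H$.

Choose equivariant complements to the kernel and the image of $\phi$ on $\bC_2\otimes P$. Then
$\phi\oplus\lambda$ is an automorphism of this module. For an equivariant map $\beta$ and a
representation with character $\chi$, let $\Det_\chi\beta$ be the determinant of the map that $\beta$
induces on the space of $G$-homomorphisms from this representation.

\begin{defn}\label{defn:A}
For a virtual permutation character $\chi$ of $G$, set
$A(\chi)=L^*_{S,T}(\chi)/\Det_\chi(\phi\oplus\lambda)$.
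\end{defn}

If $\chi=\Ind_H^G\triv$, then the denominator is the regulator of $F^H$ times a $2$-adic integer with
the same valuation as $h_{S,T}(F^H)$. By the class number formula, $A$ therefore takes values in
$\bZ_2^\times$, and it does not depend on the isomorphism $\bC\cong\bC_2$. A different choice of $S$,
$T$ or $\phi$ multiplies $A$ by $\chi\mapsto\Det_\chi u$ for some $u\in\bZ_2[G]^\times$. Induction
from a subgroup and inflation from a quotient turn $A$ into a possible choice of $A$ for the
corresponding subextension. See \cite{Bur01} and \cite[\S3]{BKS} for these facts.

Suppose that $G$ has exponent $2$. Then $\bZ[\frac12][G]$ is a maximal order, so away from $2$ the
ETNC follows from the class number formula. Thus the ETNC for $F/k$ says that $A$ is \emph{integral},
by which we mean that there is $u\in\bZ_2[G]^\times$ with $A(\chi)=\chi(u)$ for all irreducible
characters $\chi$.

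\begin{lem}\label{lem:crit}
If $A$ is integral, then (\ref{eq:cong}) holds for all $\chi_1,\ldots,\chi_j$. Conversely, if
(\ref{eq:cong}) holds for all subsets of one basis of the character group, then $A$ is integral.
\end{lem}
\begin{proof}
Let $u^\chi$ be the twist of a unit $u$ by $\chi$. If $u\equiv1\bmod 2^j$, then
$u/u^\chi\equiv1\bmod2^{j+1}$, and this gives the first claim. For the second, let $(g_i)$ be dual to
the basis $(\chi_i)$, and write $\chi_J=\prod_{i\in J}\chi_i$. We may assume that $A(\triv)=1$. If
$A(\chi_{J'})=1$ for all $J'\subsetneq J$, then $A(\chi_J)=1+2^{|J|}c$ with $c\in\bZ_2$. Dividing by the
unit $1+c\prod_{i\in J}(1-g_i)$ makes this value $1$, and only affects those $\chi_{J'}$ with
$J'\supseteq J$. Now use induction on $|J|$.
\end{proof}

\subsection{$2$-adic regulators}\label{sec:reg}
From now until the end of section \ref{sec:k0}, we fix an imaginary quadratic field $k_0\subset\bC$ in
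which $2=\fp\fpb$ splits, where $\fp$ is the prime induced by $\bC\cong\bC_2$. All fields will contain
$k_0$.

Let $M$ have degree $n$ over $k_0$. Write $M_\fp$ for the product of its completions above $\fp$, write
$\cO$ for the ring of integers of $M_\fp$, and $\fm$ for the radical of $\cO$. The set $\Sigma$ of
$k_0$-embeddings $M\to\bC$ is both the set of infinite places of $M$ and the set of homomorphisms
$M_\fp\to\bC_2$. We fix an ordering of $\Sigma$ and an isomorphism
$\fm\cong\bZ_2[\Sigma]=\bZ_2\otimes Y_M$. We call a quantity \emph{local} if it only depends on the
completions above $\fp$ of the fields and characters involved, and on choices, such as these, that
refer only to those completions.

By a \emph{$\Gamma$-extension} we mean a homomorphism from $G_M$ to a finite abelian group $\Gamma$
that is unramified outside $S$ and $\fp$, or the corresponding Galois algebra $M'$. Let $I$ be the
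augmentation ideal of the group ring of $\Gamma$. Let $I_v$ be the ideal generated by the elements
$g-1$ for $g$ in the decomposition group at $v$.

Suppose that $M'/M$ is unramified above $\fp$, and let $\phi:P\to P$ be attached to it. The radical
$\fm'$ is free over $\bZ_2[\Gamma]$, so our isomorphism lifts to $\fm'\cong\bZ_2\otimes Y_{M'}$.
Iwasawa's $2$-adic logarithm therefore gives a map
\[\ell:U_{M'}\to\bQ_2\otimes Y_{M'},\]
whose denominators are bounded in terms of $M_\fp$. Since $\ker\phi$ is saturated in $P$, we can extend
$\ell$ to $P$ with the same denominators. The composite $P\to\bZ_2\otimes X_{M'}\to\bZ_2\otimes Y_{M'}$
is a split surjection, so $P=P'\oplus(\bZ_2\otimes Y_{M'})$ with $\phi(P)\subseteq P'$. Define
\[f=\det(\phi+\ell)\in2^{-e}\bZ_2[\Gamma],\]
where $e$ only depends on $M_\fp$. This does not depend on the extension of $\ell$, and the other
choices change it by a unit. Up to a unit, adding an unramified prime $v$ to $S$ multiplies $f$ by
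$1-\Fr_v^{-1}$, and adding it to $T$ multiplies $f$ by $1-\N v\Fr_v^{-1}$.

Write $S=\{v_1,\ldots,v_s\}$, let $u_1,\ldots,u_{n+s-1}$ be a basis of $U_M$, and use all places except
$v_s$ as coordinates on $X_M$. Set
\[R=\frac{\zeta^*_{S,T}(M)}{\det\lambda}\cdot
\det\bigl(\ell(u_i)\bigm|\rec_{v_1}(u_i)-1,\ldots,\rec_{v_{s-1}}(u_i)-1\bigr)_i
\in 2^{-e}I^{s-1}/2^{-e}I^s.\]
The first factor is $\pm h_{S,T}(M)$, and its sign makes $R$ independent of the basis. Adding an
unramified prime $v$ to $S$ multiplies $R$ by $1-\Fr_v^{-1}$, since both determinants become block
triangular.

\begin{prop}\label{prop:f}
Let $M'/M$ be unramified above $\fp$, and suppose that $h_{S,T}(M)=1$.
\begin{enumerate}
\item[(a)] We have $f\in2^{-e}I_{v_1}\cdots I_{v_{s-1}}$.
\item[(b)] We have $f\equiv A(\triv)^{-1}R \pmod{2^{-e}I^s}$.
\item[(c)] If $S$ contains no prime above $\fp$, then $f$ is a unit times $\det\Phi$. Here $\Phi$ is a
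square matrix over $\bZ_2[\Gamma]$ that represents the \emph{Selmer complex}, that is, the fibre of the
localisation map from $[P\to P']$ to the local units $1+\fm'$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The cokernel of $P\to P'$ maps onto $\bigoplus_{j<s}\bZ_2[\Gamma]/I_{v_j}$. So the maximal minors
of this map lie in the stated product of ideals.

(b) Modulo $I^2$, the map $\phi$ induces a Bockstein homomorphism $U_M\to X_{M,S}\otimes I/I^2$. By
\cite[Lemma 5.20]{BKS}, see also \cite{Bur07}, it is
\begin{equation}\label{eq:bock}
u\mapsto\sum_{v\in S}v\otimes(\rec_v(u)-1).
\end{equation}
(The sign is the one forced by the independence of $A$ of the set $S$.) Choose bases of $P$ adapted to
the kernel and the image of $\phi$ modulo $I$. Then the leading term of $f$ is the second determinant
in the definition of $R$, multiplied by the same constant that turns $\det\lambda$ into
$\Det_{\triv}(\phi\oplus\lambda)$.

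(c) For large $j$ the logarithm maps $1+\fm'^j$ isomorphically onto $\fm'^j$. The modules
$(1+\fm')/(1+\fm'^j)$ and $\fm'/\fm'^j$ have filtrations with the same cohomologically trivial
quotients. Hence $1+\fm'$ has projective dimension at most $1$, and the logarithm identifies its
determinant with that of $\fm'$.
\end{proof}

\section{A $2$-adic class number formula}\label{sec:an}
Let $E$ be an elliptic curve over $W$ with complex multiplication by $\cO_{k_0}$, acting on the Lie
algebra through the given embedding, and with principal period lattice. Fix an isomorphism of its
formal group with $\widehat{\mathbb G}_m$. Using the standard differential on the latter, write
$E(\bC)=\bC/\Omega\cO_{k_0}$.

In this section $\N$ denotes the norm from $M$ to $k_0$, except that $\N v$ remains the absolute norm
of a prime. The integer $\nu$ runs through the large factorials. Let $h$ be the class number of $k_0$.
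For an ideal $\fa$ of $M$, put $\psi_\nu(\fa)=\alpha^{\nu/h}$, where $\alpha$ generates the $h$-th
power of the norm of $\fa$ to $k_0$. Thus $\psi_\nu((b))=\N(b)^\nu$. As $\nu\to\infty$, the value
$\psi_\nu(v)$ tends $2$-adically to $0$ if $v\mid\fp$, and to $1$ otherwise.

Let $S$ contain no prime above $\fp$. For a character $\chi$ of a $\Gamma$-extension, let $\ff_\chi$
and $\fd$ be the parts above $\fp$ of the conductor of $\chi$ and of the different of $M$. Define
\[\mathcal L(\chi)=\prod_{v\in T}\bigl(1-\N v\,\chi(v)^{-1}\bigr)\cdot
\lim_{\nu}\ \psi_\nu(\ff_\chi\fd)\Bigl(\frac{(\nu-1)!}{\Omega^\nu}\Bigr)^n
\sum_{(\fa,S\ff_\chi)=1}\frac{1}{\chi(\fa)\psi_\nu(\fa)}.\]
The sum converges absolutely in $\bC$, and the limit is taken in $\bC_2$. By the Euler product and the
conductor-discriminant formula, $\mathcal L$ satisfies Artin formalism.

We call $S$ \emph{large} for $M$ if it contains all primes above $\fpb$ and none above $\fp$, if
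$h_{S,T}(M)=1$, and if $s$ exceeds a bound depending only on $n$, which will appear in the proof below.

\begin{thm}\label{thm:cnf}
Let $S$ be large for $M$. For every $\Gamma$-extension the limits above exist, and there is an element
$\theta\in W[\Gamma]$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\chi(\theta)=\tau(\chi)\mathcal L(\chi)$ with a local constant $\tau(\chi)\neq0$.
Moreover $\tau(\chi\eta)=\eta(\ff_\chi)\tau(\chi)$ if $\eta$ is unramified above $\fp$.
\item[(b)] We have $\theta\in I_{v_1}\cdots I_{v_{s-1}}$.
\item[(c)] If the extension is unramified above $\fp$, then $\theta\equiv c\,R\pmod{2^{-e}I^s}$, where
$c=c(M_\fp)\in W^\times$ is local and independent of $S$, $T$ and $\Gamma$.
\end{enumerate}
\end{thm}
The proof takes up the rest of this section.

\subsection{The Eisenstein class}
Fix $\fc\in T$. Let $\cU$ be the group of $S$-units that are $1$ modulo $\fc$, and let $\cU_0$ be its
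subgroup of units. They are free abelian of ranks $n+s-1$ and $n-1$.

For a fractional ideal $\fa$ supported on $S$, let $\cA_\fa=\fa\otimes_{\cO_{k_0}}E$, so that
$\cA_\fa(\bC)=\bC^\Sigma/\Omega\fa$. Inclusions of ideals give finite \'etale maps, and $\cU$ acts on the
$W$-scheme $\cA=\varprojlim\cA_\fa$. The kernels of the projections identify $M_S=\prod_{v\in S}M_v$
with a subgroup of $\cA(W)$. Choose a non-zero $\fc$-torsion point $P_\fc\in\cA(W)$. It is fixed by
$\cU$.

The formal group of $\cA$ is $\cO\otimes\widehat{\mathbb G}_m$. Its character group is the inverse
different $V\subset M_\fp$, so its coordinate ring is $W[[V]]$. Fix a large $r$, and let $\cH$ be the
$n$-th local cohomology of the structure sheaf along the $\fp^r$-torsion. Fix a generator of the
invariant $n$-forms, and take residues against its products with characters. This identifies $\cH$
with the module of functions $V\to W$ that are polynomial on the cosets of $2^rV$. By Mahler's theorem,
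$\cH/2^m$ is the module of all locally constant functions $V\to W/2^m$. An element $u\in\cO^\times$
acts by $(uh)(x)=\N(u)h(ux)$.

Let $D$ be a $W$-module, and let $\cB$ be the complex of global sections of the Godement resolution of
$\cO_\cA\otimes D$. Let $\cB_1$ consist of the sections supported on $Z+\cA[\fp^r]$ for some compact open
$Z\subset M_S$. Let $\cB_0\subset\cB_1$ be defined in the same way with $0\notin Z$. These two complexes
have cohomology only in degree $n$, where it is $C_c(M_S,\cH\otimes D)$ and
$C_c(M_S\smallsetminus0,\cH\otimes D)$, respectively. Here $C_c$ denotes locally constant functions
with compact support.

We have $H^0(\cB)=D$. If $\bar\pi$ generates a power of $\fpb$, then it acts on
$H^i(\cA_\fa,\cO)$ as $\pi^i$, and $\pi\in2W$. So for $i>0$ the group $H^i(\cB)$ is a $\bQ_2$-vector
space, on which an element of $\cU$ acts as a scalar different from $1$. Its $\cU$-homology therefore
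vanishes. Taking hyperhomology, we obtain an exact sequence
\[D\to\mathbb H_0(\cU,\cB/\cB_0)\to H_{n-1}\bigl(\cU,C_c(M_S\smallsetminus0,\cH\otimes D)\bigr)\to0.\]
Restriction to the sections $0$ and $P_\fc$ gives two maps from the middle term to $H_0(\cU,D)=D$, and
both are the identity on $D$. Their difference is thus a map
\[\Eis:H_{n-1}\bigl(\cU,C_c(M_S\smallsetminus0,\cH\otimes D)\bigr)\to D,\]
which is functorial in $D$.

On the formal group, forgetting supports and evaluating at the origin gives a morphism
$\cH\otimes D[-n]\to D$ in the derived category of modules over the abstract group $\cO^\times$. Let
$\epsilon:H_n(\cO^\times,\cH\otimes D)\to D$ be the induced map. We use the same letter for its
composite with the map from the homology of $\cU$.

\begin{lem}\label{lem:res}
Let $\partial$ be the connecting map in $\cU$-homology of the sequence
\[0\to C_c(M_S\smallsetminus0,\cH\otimes D)\to C_c(M_S,\cH\otimes D)\to\cH\otimes D\to0.\]
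Then $\Eis\circ\partial=\pm\epsilon$, with a sign that only depends on $n$.
\end{lem}
\begin{proof}
The image of a class $y$ under $\cB_1/\cB_0\to\cB/\cB_0$ is a lift of $\pm\partial y$. This lift
vanishes near $P_\fc$, and its restriction to the origin is $\epsilon(y)$.
\end{proof}

\subsection{Relation with $L$-values}
Let $z_\sigma$ be the coordinates on $\bC^\Sigma$, and write $\N(z)=\prod z_\sigma$. The group $\cU_0$
acts freely and cocompactly on $\cY=\bR_{>0}^\Sigma/\bR_{>0}$ by
$y_\sigma\mapsto|\sigma u|^{-2}y_\sigma$. The ordering of $\Sigma$ orients $\cY$, and so determines a
fundamental class $[\cU_0]$.

\begin{lem}\label{lem:series}
Let $g:M\to\bC$ be supported on a fractional ideal, periodic modulo $\fa$ and invariant under $\cU_0$.
Let $Z\subset\cA_\fa(\bC)$ be its support. There is a class in
$H^{n-1}_{\cU_0}(\cA_{\fa,\bC}\smallsetminus Z,\cO)$ whose boundary in local cohomology at $\Omega b$ is
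$g(b)[\N(z)^{-\nu}]$. Its value on $[\cU_0]$ at a $\cU_0$-fixed torsion point $\Omega b_0\notin Z$ is
\[\pm\Omega^{-n\nu}\sum_{b\in M^\times/\cU_0}g(b+b_0)\N(b)^{-\nu},\]
with a sign that only depends on $n$.
\end{lem}
\begin{proof}
Two classes with the same boundary differ by a class on the projective variety $\cA_\fa$. So by GAGA it
suffices to construct an analytic class. Equivariant cohomology is computed by invariant forms on the
product with $\cY$, with the differential $\mathsf d=\bar\partial+d_y$.

Let $\rho$ be a smooth decreasing function that is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The form
\[\omega=\N(z)^{-\nu}\bigwedge_\sigma\mathsf d\,\rho(y_\sigma|z_\sigma|^2)\]
on $\bC^\Sigma\times\bR_{>0}^\Sigma$ is smooth, closed and $\cU_0$-invariant. Integrating it along the
rays of $\bR_{>0}^\Sigma$ gives a smooth closed invariant $(n-1)$-form $\eta$ on
$(\bC^\Sigma\smallsetminus0)\times\cY$. Fix $y$ and a monomial $z^\alpha$. By Stokes's theorem, the
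integral of $\eta\wedge z^\alpha dz$ over the unit sphere is $\pm\int_{\bC^\Sigma}\omega\wedge z^\alpha dz$.
This is $\pm(2\pi i)^n$ if $z^\alpha=\N(z)^{\nu-1}$, and is $0$ otherwise. So the boundary of $\eta$ is
$\pm[\N(z)^{-\nu}]$.

The form $\eta$ is homogeneous of degree $-n\nu$ in $z$. Hence $\sum_b g(b)\eta(z-\Omega b,y)$ converges
with all its derivatives, and up to sign it has the required boundary. Finally,
$\int_\cY\eta(z,\cdot)=\pm\N(z)^{-\nu}$ when $\N(z)\ne0$, and unfolding gives the stated value.
\end{proof}

Write $\rec_S$ and $\rec_\fp$ for the reciprocity maps on $M_S^\times$ and $M_\fp^\times$. Their product
is trivial on $\cU$. Let $\delta$ generate the different of $M_\fp$, and define a function on $V$ by
\[h_\nu(x)=\rec_\fp(\delta x)^{-1}\N(\delta x)^{\nu-1}\ \text{ if }\delta x\in\cO^\times,\qquad
h_\nu(x)=0\ \text{ otherwise}.\]
For large $r$ it lies in $\cH[\Gamma]$. Let $\mathcal F\subset M_S^\times$ be a fundamental domain for
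$\cU/\cU_0$ that is a union of cosets of the local units. Let $g_\nu$ be the function
$\rec_S\cdot\psi_\nu$ on $\mathcal F$, extended by zero. Then $g_\nu\otimes h_\nu$ is
$\cU_0$-invariant, and we let $y_\nu$ be the image of $[\cU_0]\otimes g_\nu\otimes h_\nu$ in the homology
of $\cU$.

Modulo $2^m$ these formulae also make sense for $\nu=0$, and $y_\nu\equiv y_0$ for all large $\nu$. So
the elements $\Eis(y_\nu)\in W[\Gamma]$ converge. We define
\[\theta=\Fr_\fc^{-1}\prod_{v\in T\smallsetminus\fc}(1-\N v\Fr_v^{-1})\cdot\lim_\nu\Eis(y_\nu).\]

\begin{proof}[Proof of Theorem \ref{thm:cnf}(a)]
The character $x\in V$ takes the value $\mathbf e(\Tr xb)$ at the torsion point $b\in M_\fp/\cO$, where
$\mathbf e$ is a character of $\bQ_2$ with kernel $\bZ_2$. Near that point it is this value times
$\exp\sum\sigma(x)z_\sigma$. So the polar part $(\nu-1)!^n[\N(z)^{-\nu}]$ at $b$ corresponds to a local
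constant times the function $\mathbf e(\Tr xb)\N(x)^{\nu-1}$. Write
$h_1(x)=\sum_bg_\fp(b)\mathbf e(\Tr xb)$. Then $\Eis(y_\nu)$ is computed by Lemma \ref{lem:series} with
$g=g_\nu g_\fp$, supported on the elements that are integral outside $S$ and $\fp$.

Apply a character $\chi$. Since $h_{S,T}(M)=1$, the value at $0$ runs $\N\fc-1$ times over each ideal
prime to $S$. The value at $P_\fc$ runs once over those with a simple pole at $\fc$. Let
$\xi=\chi(\fc)^{-1}\psi_\nu(\fc)^{-1}$, and note that
$(\N\fc-1)-\xi^{-1}(1-\xi)=-\xi^{-1}(1-\N\fc\,\xi)$. Thus, up to a local constant independent of $\nu$
and $\chi$, the number $\chi(\Eis(y_\nu))$ is
\[\xi^{-1}(1-\N\fc\,\xi)\,\N(\delta)^{\nu}\Bigl(\frac{(\nu-1)!}{\Omega^\nu}\Bigr)^n
\sum_{(\fa,S\fp)=1}\frac1{\chi(\fa)\psi_\nu(\fa)}
\sum_{b\in M_\fp^\times/\cO^\times}\frac{\chi(g_\fp(b))}{\chi(\rec_\fp b)\psi_\nu(b)}.\]
The last sum is a product over the primes $v\mid\fp$. If $\chi$ is ramified at $v$, then the factor is a
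non-zero Gauss sum times the value of $\psi_\nu$ on the conductor at $v$. Otherwise it is
\[\frac{1-\chi(v)\psi_\nu(v)/\N v}{1-\chi(v)^{-1}\psi_\nu(v)^{-1}},\]
and the numerator tends to $1$. Also $\N(\delta)^\nu/\psi_\nu(\fd)\to1$. This proves (a), with
$\tau(\chi)$ a local constant times the product of the Gauss sums.
\end{proof}

\subsection{The leading term}
We begin with a local computation. Let $h^\circ$ be the function $h_0$ for the trivial extension. It is
invariant under $\cO^\times$.

\begin{lem}\label{lem:local}
There is a local constant $c\in W^\times$ such that for all $u_1,\ldots,u_n\in\cO^\times$ and all $m$,
\[\epsilon(u_1\wedge\cdots\wedge u_n\otimes h^\circ)\equiv c\det(\ell(u_i))\pmod{2^m}.\]
\end{lem}
\begin{proof}
In the limit over $m$, the left hand side is an alternating multilinear map $(\cO^\times)^n\to W$. So it
is a multiple of the determinant, and we have to show that the factor is a unit.

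Let $U'=1+4\cO$ and $V'=4V$. The ball $Z=\delta^{-1}+V'$ is an orbit both for the dilations by $U'$ and
for the translations by $V'$. The group $V'$ acts on $W[[V]]$ by multiplication, and hence on $\cH$ by
translation. The morphism that defines $\epsilon$ is equivariant for $\Delta=V'\rtimes U'$. Modulo $2$
the characteristic function $1_Z$ is $\Delta$-invariant, so $y\mapsto\epsilon(y\otimes1_Z)$ is a class
$\alpha\in H^n(\Delta,\bar\bF_2)$.

The class $\alpha$ is non-zero on a basis $x_1,\ldots,x_n$ of $V'$. Indeed, the elements $[x_i]-1$
generate an ideal of $\bar\bF_2[[V]]$ that is primary to the maximal ideal. So forgetting supports
induces an isomorphism on their Koszul homology. This isomorphism is $V$-equivariant, so it sends $1_Z$
to a generator of $\bar\bF_2[V/V']$, and a generator has non-zero augmentation.

The group $\Delta$ acts on $Z/4V'$ by translations. This gives a homomorphism
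$(\xi_1,\ldots,\xi_n):\Delta\to V'/2V'\cong\bF_2^n$ that lifts modulo $4$, and that is surjective both on
$V'$ and on $U'$. It follows that the Hochschild--Serre spectral sequence for $V'\subset\Delta$
degenerates, and that $H^*(\Delta,\bar\bF_2)$ is the exterior algebra on $H^1$. Each $\xi_i\cup1_Z$ is
the coboundary of a coordinate function on $Z$, so $\xi_i\cup\alpha=0$. Thus $\alpha$ is a non-zero
multiple of $\xi_1\cdots\xi_n$, and so it is non-zero on a basis of $U'$.

Now $h^\circ$ is a sum of $[\cO^\times:U']$ translates of $1_Zh^\circ$ by elements of $\cO^\times$, and
they all contribute equally. So on a basis of $U'$ the left hand side is a unit times
$[\cO^\times:U']$. The determinant is a unit times $[\fm:4\cO]$, which has the same valuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cnf}(b) and (c)]
We work modulo $2^m$ for arbitrary $m$. Let $M_{v_j}^\times$ act on $W[\Gamma]$-valued functions on
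$M_{v_j}$ by $(bg)(x)=\rec_{v_j}(b)g(b^{-1}x)$. Let $1_j$ be the characteristic function of the
valuation ring, and let $g_j=\rec_{v_j}\cdot1_j$, with $g_j(0)=0$. Define $1$-cocycles
\[z_j(b)=(b-1)g_j,\qquad z_j'(b)=(b-1)(g_j-1_j).\]
Then $z_j$ takes values in $C_c(M_{v_j}^\times,W[\Gamma])$, while $z_j'$ takes values in
$C_c(M_{v_j},I_{v_j})$, and $z_j'(b)(0)=1-\rec_{v_j}(b)$.

Since $\rec_S\rec_\fp$ is trivial on $\cU$, the cup product $z_1\cdots z_sh_0$ is an $s$-cocycle for the
untwisted action of $\cU$ on $C_c(M_S^\times,\cH[\Gamma])$. It is obtained from the generator of
$H^s(\bZ^s,\bZ[\bZ^s])$ by pulling back along the valuations and multiplying by the invariant function
$\rec_S\otimes h_0$. Orient $\cU$ by means of $[\cU_0]$ and the valuations. Then Shapiro's lemma gives
\[y_0=\pm[\cU]\cap z_1\cdots z_sh_0.\]
Here and in the next display but one, the signs only depend on $n$ and $s$. Now
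\[z_1\cdots z_s-z_1'\cdots z_s'=d\beta,\qquad
\beta=\sum_{j=1}^s(-1)^{j-1}z_1'\cdots z_{j-1}'\,1_j\,z_{j+1}\cdots z_s.\]
Modulo $J=I_{v_1}\cdots I_{v_s}$ the product $z_1'\cdots z_s'$ vanishes. So modulo $J$, the class $y_0$ is
$\pm\partial([\cU]\cap\beta(0)h_0)$. Only the last term of $\beta$ is non-zero at $0$, and it takes values
in $I_{v_1}\cdots I_{v_{s-1}}$. Hence Lemma \ref{lem:res} gives (b).

In the situation of (c) we have $h_0=h^\circ$. Modulo $I^s$, the cocycle $\beta(0)$ is the cup product of
the homomorphisms $\rec_{v_j}-1$ for $j<s$. By Lemmas \ref{lem:res} and \ref{lem:local},
\[\Eis(y_0)\equiv\pm c\det\bigl(\ell(u_i)\bigm|\rec_{v_1}(u_i)-1,\ldots,\rec_{v_{s-1}}(u_i)-1\bigr)\]
for an oriented basis $(u_i)$ of $\cU$. The sign of $\det\lambda$ on such a basis only depends on $n$ and
$s$. The remaining primes of $T$ multiply $\theta$ and $R$ by the same integer. This proves (c) up to a
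sign that depends on $n$ and $s$.

It remains to see that this sign is independent of $s$ for large $s$. Take for $M$ an abelian extension
of $k_0$ of degree $n$ with a single prime above $\fpb$. Let $\Gamma$ run through the layers of the
$\bZ_2$-extension of $k_0$ unramified outside $\fpb$. No prime splits completely in this tower, and
$\det\ell$ does not vanish on the $\fpb$-units of $M$, by the Baker--Brumer theorem \cite{Bru}. So in the
limit $R$ is non-zero for every $S$. Adding a prime $v$ to $S$ multiplies both $\theta$ and $R$ by
$1-\Fr_v^{-1}$, so the signs for $s$ and for $s+1$ agree.
\end{proof}

For $M=k_0$ we will also need the classical description of $\theta$. If $M'/k_0$ is unramified above
$\fp$, then there is an elliptic unit $\varepsilon\in U_{M'}$, the Stark unit
\cite[Ch.~IV, Prop.~3.9]{Tat}, such that
\begin{equation}\label{eq:kronecker}
\theta\in W[\Gamma]^\times\cdot\ell(\varepsilon).
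\end{equation}
This is Katz's $2$-adic Kronecker limit formula \cite[II.4.12 and II.5.2]{dS}.

\section{Factorising the class number formula}\label{sec:fac}
Let $k_\infty$ be the $\bZ_2$-extension of $k_0$ unramified outside $\fpb$, with layers $k_N$, and let
$\kappa_0:G_{k_0}\to\bZ_2$ define it. We will compare $\theta$ and $f$ along $Mk_\infty/M$.

\subsection{Derivatives at auxiliary primes}
Fix a non-principal ultrafilter on the set of positive integers $N$. All limits over $N$ are taken along
it. Let $\bW$ be the inverse limit over $m$ of the ultrapowers of $W/2^m$. This is a complete discrete
valuation ring with uniformiser $2$. Put $\Lambda=\bW[[t]]$, where $1+t$ corresponds to the generator of
$\Gal(k_\infty/k_0)$. A character $\Psi$ of finite order of this group is then a point of the open unit
disc.

An \emph{ultraprime} of $M$ is a sequence $q=(q_N)$ of primes of norm tending to infinity, with $q_N$
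completely split in $M(\mu_{2^N})$. We call it \emph{split} if $q_N$ also splits completely in $Mk_N$. The
homomorphisms $M_{q_N}^\times\to\bZ/2^N$ are spanned by the valuation $\ord_q$ and a discrete logarithm
$\log_q$. In the limit they form a free $\bZ_2$-module $H_q$ of rank $2$.

\begin{lem}\label{lem:cheb}
Let $w$ be the number of roots of unity of $2$-power order in $M$. Let $U$ be the group of $Z$-units of
$M$ for a finite set of primes $Z$, and let $h\in\Hom(U,\bZ/2^N)$. Let $\Omega'/M$ be a finite abelian
extension containing $\mu_{2^N}$, and let $\sigma\in\Gal(\Omega'/M(\mu_{2^N}))$. Then there are
infinitely many primes $q$ of degree one with Frobenius $\sigma^w$, and with a discrete logarithm that
equals $wh$ on $U$.
\end{lem}
\begin{proof}
The kernel of $U/2^N\to\Omega'^\times/2^N$ embeds into $H^1(\Gal(\Omega'/M),\mu_{2^N})$. Since the Galois
group is abelian, this is killed by $w$. By Kummer theory, every element of $w\Hom(U,\mu_{2^N})$ is
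therefore induced by an element of $G_{\Omega'}$. So we can adjust the $w$-th power of a lift of $\sigma$
to induce $wh$, and apply Chebotarev's theorem.
\end{proof}

Let $S$ be large for $M$, and let $Q$ be a finite set of distinct split ultraprimes. Let $q\in Q$ and
$a\in H_q$. Apply the lemma with $Z=S\cup Q$ and $h=-a$. By class field theory we obtain characters
$G_M\to\bZ/2^N$ with local component $wa$ at $q$, which are trivial at the other primes of $S\cup Q$, and
unramified outside $q$ and one auxiliary ultraprime. We take $\sigma$ to be a fixed element that is
trivial on $\mu_{2^\infty}$ and non-trivial on $k_\infty$.

Choose such characters $\kappa_1,\ldots,\kappa_d$ whose local components span
$\bigoplus_q\bQ_2\otimes H_q$. Together with $\kappa_0$ they define $\Gamma_N$-extensions, where
$\Gamma_N=\Gal(k_N/k_0)\times(\bZ/2^N)^d$. Add $Q$ and the auxiliary primes to $S$. In the limit,
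$\theta$ and $f$ become power series in $\Lambda[[x_1,\ldots,x_d]]$ and
$2^{-e}\bZ_2[[t,x_1,\ldots,x_d]]$, respectively. By Theorem \ref{thm:cnf}(b) and Proposition
\ref{prop:f}(a), they have no terms of degree less than $|Q|$ in the $x_i$. For the same reason, their
terms of degree $|Q|$ are multilinear forms in the local components
$a_q=\sum_ix_i\kappa_{i,q}$, for $q\in Q$.

\begin{defn}
Let $\theta_Q$ and $f_Q$ be these multilinear forms on $\prod_{q\in Q}H_q$, divided by the Euler factors
$1-\Fr_{q'}^{-1}\in\bZ_2[[t]]$ of the auxiliary primes $q'$.
\end{defn}

Thus $\theta_Q$ has coefficients in $\Lambda[1/((1+t)^b-1)]$, for some $b\neq0$ that does not depend on
$Q$. By taking the union of two families of characters, one sees that $\theta_Q$ does not depend on the
family. It also computes the terms of degree $|Q|$ for families whose local components do not span. The
same holds for $f_Q$ up to a unit of $\bZ_2[[t]]$. The Euler factor at $q$ shows that
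\begin{equation}\label{eq:ord}
\theta_{Q\cup\{q\}}(a,\ord_q)=\theta_Q(a),
\end{equation}
and similarly for $f$. Enlarging $S$ or $T$ multiplies $\theta_Q$ and $f_Q$ by the same non-zero element
of $\Lambda$, and we will do so freely.

If $\chi$ is a character of finite order that is trivial at the primes of $Q$, then we define
$\theta_Q(\chi)$ in the same way. By Theorem \ref{thm:cnf}(a), these forms satisfy Artin formalism up to
local constants and powers of $1+t$. Here a form over an extension of $M$ in which $Q$ splits is
restricted to $\prod_{q\in Q}H_q$, by using the same $a_q$ at all primes above $q$.

Let $L/M$ be a Galois extension with group $\cG$ in which $Q$ splits completely, and let $S$ be large for
all intermediate fields. Let $\mathbf U$ be the limit over $N$ of the groups of $(S\cup Q)$-units of $L$
modulo $2^N$, tensored with $\bQ_2$. For $a=(a_q)$ define the equivariant map
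\[B_L(a):\mathbf U\to\bQ_2\otimes\bigl(Y_L\oplus X_{L,S}\oplus\bZ[\cG]^Q\bigr)\]
with components $\ell$, $(\kappa_0\circ\rec_v)_{v\in S}$, and $a_q$ at the primes above $q$. By Dirichlet's
unit theorem its source and target are isomorphic. We call $Q$ \emph{regular} for $L/M$ if
$\det B_L(a)$ is not identically zero.

\begin{lem}\label{lem:lead}
\begin{enumerate}
\item[(a)] The forms $\theta_Q$ and $f_Q$ vanish to order at least $s-1$ at $t=0$. The coefficient of
$t^{s-1}$ in $f_Q$ is a non-zero constant times $\det B_M$, and that in $\theta_Q$ is $cA(\triv)$ times
this.
\item[(b)] Let $\Psi$ factor through $k_j$, let $L=Mk_j$, and let $r(\Psi)$ be the multiplicity of
$\Psi|_{G_M}$ in $X_{L,S}$. Then $f_Q$ vanishes to order at least $r(\Psi)$ at $\Psi$, and its Taylor
coefficient of that order is a non-zero constant times $\Det_\Psi B_L$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take the limit of Proposition \ref{prop:f}(b) and Theorem \ref{thm:cnf}(c), and extract the terms
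of degree $|Q|$ in the $x_i$. Since $\kappa_0$ is trivial at $Q$, each prime of $Q$ must contribute
$a_q$, and every other finite prime must contribute $t\kappa_0$. The auxiliary primes account for the
leading terms of their Euler factors.

For (b), note that the maps $\phi$ can be taken of bounded rank, so they have a limit. At the point
$(\Psi,0)$, its kernel and cokernel are the $\Psi$-components of the units and of the divisors of $L$.
The map between them given by the linear terms of $\phi$ is the Bockstein map (\ref{eq:bock}) for $L$.
Now argue as in Proposition \ref{prop:f}(b) and in part (a).
\end{proof}

\subsection{Adding a prime}
Keep $L/M$ and $Q$ as above. Let $\cV$ be the limit of the groups
$(\cO_{L,\fp}^\times\times\prod_{v\in S\cup Q}L_v^\times)/2^N$, tensored with $\bQ_2$. Let $\cV^0$ be the
subspace that is killed, via the reciprocity map, by $\kappa_0$ and by the cyclotomic character. It
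contains all non-trivial isotypic components of $\cV$.

Let $y\in\cV^0$, let $h:\mathbf U\to\bQ_2[\cG]$ be equivariant, and let $C$ be a sufficiently divisible
integer. Apply Lemma \ref{lem:cheb} over $L$, to the abelian extensions unramified outside $S$, $Q$ and
$\fp$. We obtain a split ultraprime $q^*$ of $M$ that splits in $L$, and a prime $\fq$ above it, with the
following two properties. The ideal $\fq$ has a generator $\pi$ in the ring of $(S\cup Q)$-integers whose
image in $\cV$ is $Cy$. The discrete logarithms at the conjugates of $\fq$ induce $Ch$ on $\mathbf U$. We
say that $q^*$ has \emph{type} $(y,h)$.

\begin{lem}\label{lem:reg}
The set $Q$ can be enlarged to one that is regular for $L/M$.
\end{lem}
\begin{proof}
Fix $a^0$ with all components non-zero. The formula for $B=B_L(a^0)$ defines a map on $\cV^0$, and this
map is surjective. Indeed, it is clearly surjective on the kernel of $\kappa_0$. Moreover, a generator of
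a power of $\fpb$, placed at one prime above $\fpb$, is killed by this map and by $\kappa_0$, but not by
the cyclotomic character.

The kernel and the cokernel of $B$ are isomorphic $\bQ_2[\cG]$-modules. So there are pairs $(y_i,h_i)$ for
which $u\mapsto\sum_ih_i(u)B(y_i)$ induces an isomorphism between them. Add primes of these types, with the
same $C$, and take $\log+z\ord$ at each of them. As $z\to\infty$, the Schur complement of the new block
is $B-C^2z^{-1}\sum_ih_i(\cdot)B(y_i)+O(z^{-2})$, which is invertible.
\end{proof}

Suppose now that $B_L(a^0)$ is invertible, and complete each $a_q^0$ to a basis $a_q^0,a_q^1$ of
$\bQ_2\otimes H_q$. Let $u_q\in\mathbf U$ be the preimage under $B_L(a^0)$ of a prime above $q$, and let
$u_\infty$ be the preimage of an infinite place. These elements generate a free direct summand, so we can
prescribe $h_q=h(u_q)$ and $h_\infty=h(u_\infty)$ arbitrarily. Take $y$ to be supported above $Q$ and killed
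by all the $a_q^0$. We can prescribe its images $y_q$ under the $a_q^1$ arbitrarily in the augmentation
ideal of $\bQ_2[\cG]$.

Add a prime $q^*$ of type $(y,h)$. Fix $q\in Q$, and specialise the variables to $a_q^0+za_q^1$ at $q$, to
$a^0$ at the other primes of $Q$, and to $\log+z'\ord$ at $q^*$. Then $B_L$ is block triangular, with one
constant invertible block and one block
\begin{equation}\label{eq:block}
\begin{pmatrix}1+\alpha z&Cy_qz\\ Ch_q&z'+\beta\end{pmatrix},\qquad\alpha,\beta\in\bQ_2[\cG],
\end{equation}
whose columns correspond to $u_q$ and $\pi$.

The next lemma deals with the points of the disc that are not of finite order.

\begin{lem}\label{lem:prim}
Let $\fP$ be a prime of height one of $\bZ_2[[t]]$ modulo which $1+t$ has infinite order, and let $L/M$ be
a finite Galois extension. Suppose that $1-\N v\Fr_v^{-1}\notin\fP$ for all $v\in T$. Then there is a set
$Q$, split in $L$, such that some coefficient of $f_Q$ is a unit at $\fP$.
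\end{lem}
The condition on $T$ always holds for $\fP=(2)$. For any other $\fP$ it holds for a suitable $T$, since the
cyclotomic character is infinitely ramified above $\fp$.
\begin{proof}
Let $K$ be the residue field at $\fP$ and $\Psi:G_M\to K^\times$ the tautological character. Let $\Phi$ be
the limit of the matrices of Proposition \ref{prop:f}(c) for the layers of $k_\infty$. The character
$\Psi^{-1}(1)$ is non-trivial at the primes in $T$ and above $\fp$. So the kernel of $\Phi\otimes K$ is a
subspace of $H^1(M,\Psi^{-1}(1))$. The character $\Psi$ is non-trivial at the primes in $S$. So, by class
field theory, the dual of the cokernel is a subspace of $H^1(M,\Psi)$. The two spaces have the same
dimension $r$.

Let $L'=Lk_\infty(\mu_{2^\infty})$. The subgroup $\Gal(L'/L)$ is central in $\Gal(L'/M)$, and both
characters are non-trivial on it. Therefore both spaces embed into $\Hom(G_{L'},K)$. A group is not the
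union of two proper subgroups. So we can find successively $g_1,\ldots,g_r\in G_{L'}$ such that evaluation
at these elements maps each of the two spaces isomorphically onto $K^r$.

Let $Q$ consist of ultraprimes whose Frobenii converge to the $g_i$. Adding $Q$ to $S$ borders $\Phi$ by $r$
columns and $r$ rows. The columns are the classes of the new primes in the cokernel, that is, of the $g_i$.
The rows vanish at $x=0$. They come from the local complexes at $Q$, so that the coefficient of $\log_q$ in
the row of $q$ evaluates an unramified class at the Frobenius, up to sign. Hence, modulo $\fP$, the new
columns span the cokernel of $\Phi$, and for $a=(\log_q)_q$ the new rows are injective on its kernel. The
bordered determinant, which is $f_Q(a)$ up to a unit, is therefore non-zero in $K$.
\end{proof}

\subsection{Characters of finite order}
Write $\theta_Q^*(\Psi)$ and $f_Q^*(\Psi)$ for the first non-zero Taylor coefficients at $\Psi$. Write
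$\sim$ for equality up to a non-zero constant.

\begin{prop}\label{prop:torsion}
Let $\Psi$ be a character of finite order of $\Gal(k_\infty/k_0)$. Every $Q$ can be enlarged so that
$\theta_Q$ and $f_Q$ vanish to the same finite order at $\Psi$, and $\theta_Q^*(\Psi)\sim f_Q^*(\Psi)$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:lead} and \ref{lem:reg}, we may assume that $\Psi$ is non-trivial on $G_M$. Let $M'$ be
the extension of $M$ that it cuts out.

\emph{Step 1: the statement up to conjugacy.} Suppose that $Q$ is regular for $M'/M$. Apply Lemma
\ref{lem:lead}(a) to $M'$ and to its subfield of index $2$ over $M$, and use Artin formalism. The faithful
characters of $\Gal(M'/M)$ are conjugate over $\bW[\frac12]$. So $\theta_Q$ vanishes to order exactly
$r(\Psi)$ at $\Psi$, and
\begin{equation}\label{eq:prod}
\prod_{\Psi'}\theta_Q^*(\Psi')\sim\prod_{\Psi'}\Det_{\Psi'}B_{M'},
\end{equation}
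where $\Psi'$ runs over these characters.

Now add a prime $q^*$ with $\Psi(y_qh_q)\neq0$ for all $q\in Q$. A factorisation of a multilinear form
partitions its arguments. But the $\Psi$-determinant of (\ref{eq:block}) is not the product of a
polynomial in $z$ and a polynomial in $z'$. So every $q$ lies in the same part as $q^*$, and
$\Det_\Psi B_{M'}$ is absolutely irreducible, as are its conjugates. By unique factorisation in
(\ref{eq:prod}), there is an odd integer $j$ with
\begin{equation}\label{eq:j}
\theta^*_Q(\Psi)\sim\Det_{\Psi^j}B_{M'}.
\end{equation}
By (\ref{eq:ord}) we may remove $q^*$ again. For the same reason, (\ref{eq:j}) holds with the same $j$ for
all regular subsets of $Q$. In view of Lemma \ref{lem:lead}(b), it suffices to construct one regular set
for which (\ref{eq:j}) forces $\Psi^j=\Psi$ on $G_M$, and to include it in $Q$.

\emph{Step 2: a polynomial that detects $\Psi$.} Let $L$ be a Galois extension of $k_0$ that contains $M$
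and the field cut out by $\Psi$, and let $\cG=\Gal(L/k_0)$. Take $S$ and $T$ to come from $k_0$. Choose a
non-empty set of split ultraprimes of $k_0$ that is regular for $L/k_0$, and an element $q$ of it. Add a
prime $q^*$ as before, with $\Psi(h_\infty)\neq0$, with $y_q$ in the simple factor $\bQ_2(\Psi)$ of
$\bQ_2[\cG]$, and with $\Psi(y_qh_q)$ a non-zero generator of the field $\bQ_2(\Psi)$. Call the resulting
set $Q$, and specialise all forms to the two variables $z,z'$ of (\ref{eq:block}). Then
$\Det_\Psi B_L$ is a constant multiple of the irreducible polynomial
\[\Pi=(1+\Psi(\alpha)z)(z'+\Psi(\beta))-C^2\Psi(y_qh_q)z.\]
The other conjugates of $\Psi$ give irreducible polynomials that are not proportional to $\Pi$. For all
remaining irreducible characters $\rho$ of $\cG$ the matrix (\ref{eq:block}) is triangular, so that
$\Det_\rho B_L$ is a polynomial in $z$ times a polynomial in $z'$. Hence, for every character $\rho$,
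\begin{equation}\label{eq:val}
\ord_\Pi\Det_\rho B_L=\langle\Psi,\rho\rangle.
\end{equation}

\emph{Step 3: a Heilbronn character.} Let $\chi$ be a linear character of a subgroup $H\leq\cG$. Let
$n(H,\chi)\geq0$ be the multiplicity of $\Pi$ in the first non-zero Taylor coefficient at $t=0$ of the
specialised form $\theta_Q(\chi)$ over $L^H$. This form is non-zero, because it divides the form of the
field cut out by $\chi$, to which Lemma \ref{lem:lead}(a) applies. By Artin formalism and Brauer induction,
there is a virtual character $\xi$ of $\cG$ with
\[n(H,\chi)=\langle\xi,\Ind_H^\cG\chi\rangle\]
for all $H$ and $\chi$. By Lemma \ref{lem:lead}(a) for $L$ and (\ref{eq:val}), we have $\xi(1)=1$. The
restriction of $\xi$ to a cyclic subgroup has non-negative multiplicities, so it is a linear character.
Thus $|\xi(g)|=1$ for all $g$. Hence $\langle\xi,\xi\rangle=1$, and $\xi$ is a linear character of $\cG$.

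\emph{Step 4: elliptic units.} Work over the base $k_0$, and let $\varepsilon\in\ker\phi$ be as in
(\ref{eq:kronecker}). Let $\ell'$ be a linear form on $P$ that induces the valuations above $q^*$ on the
units of the field cut out by $\Psi$. Define $f'$ like $f$, with $\ell'$ in place of $\ell$. Cramer's rule
gives $f\,\ell'(\varepsilon)=\ell(\varepsilon)f'$. So in the limit $f$ divides $\theta f'$, up to a power
of $2$. Take the terms of lowest degree in the $x_i$, and then the first Taylor coefficient at $\Psi$.

As in Lemma \ref{lem:lead}(b), the coefficient for $f'$ is a constant times the $\Psi$-determinant of the
map obtained from $B_L$ on replacing $\ell$ by $\ord_{q^*}$. After specialisation, this determinant does
not depend on $z'$. At $z=0$ it is a non-zero multiple of $\Psi(h_\infty)$. It is therefore not divisible
by $\Pi$. Since $\Pi$ divides the coefficient for $f$, it divides that for $\theta$. So
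$\langle\xi,\Psi\rangle>0$, and $\xi=\Psi$.

Finally, return to $M$. The multiplicity of $\Pi$ on the left of (\ref{eq:j}) is
$\langle\xi,\Ind(\Psi|_{G_M})\rangle=1$. On the right it is $\langle\Psi,\Ind(\Psi^j|_{G_M})\rangle$, by
(\ref{eq:val}). Hence $\Psi^j=\Psi$ on $G_M$.
\end{proof}

\begin{thm}\label{thm:mc}
Let $M$ be any finite extension of $k_0$, let $S$ be large for $M$, and let $Q$ be a finite set of split
ultraprimes. Then $\theta_Q=uf_Q$ for some $u\in\Lambda^\times$.
\end{thm}
\begin{proof}
By (\ref{eq:ord}) we may enlarge $Q$, so assume that it is regular for $M/M$. For all $\Psi$ of large
order, $f_Q(\Psi)$ is non-zero, and the forms attached to all enlargements of $Q$ are regular at $\Psi$.
Proposition \ref{prop:torsion} and (\ref{eq:ord}) then show that $\theta_Q(\Psi)\sim f_Q(\Psi)$. So the
$2\times2$ minors formed from the coefficients of $\theta_Q$ and $f_Q$ have infinitely many zeros, and they
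vanish by Weierstrass preparation. Thus $\theta_Q=uf_Q$ with $u$ in the field of fractions of $\Lambda$. Up
to units, $u$ does not depend on $Q$, $S$ or $T$.

By Proposition \ref{prop:torsion}, $u$ has no pole at a character of finite order. Any other prime of
$\Lambda$ at which $u$ has a pole divides $f_Q$, and so lies above a prime $\fP$ as in Lemma
\ref{lem:prim}. But for suitable $Q$ and $T$, the form $f_Q$ has a unit coefficient at $\fP$, while
$\theta_Q$ is integral there. Hence $u\in\Lambda$. By Lemma \ref{lem:lead}(a), $u(0)=cA(\triv)$ is a unit.
\end{proof}

\begin{rmrk}
For empty $Q$, Proposition \ref{prop:f}(c) shows that this is the main conjecture of Iwasawa theory for
$Mk_\infty/M$, including the equality of $\mu$-invariants.
\end{rmrk}

\section{Class number congruences -- main results}\label{sec:main}
We can now prove the two theorems of the introduction.

\subsection{Base fields that contain $k_0$}\label{sec:k0}
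\begin{prop}\label{prop:localglobal}
Let $F/k$ and $F'/k'$ be multiquadratic extensions with the same group $G$, where $k$ and $k'$ contain
$k_0$. Suppose that there is a $G$-equivariant isomorphism of $\bQ_2$-algebras $F_\fp\cong F'_\fp$. Then the
ETNC holds for $F/k$ if and only if it holds for $F'/k'$.
\end{prop}
\begin{proof}
Let $S$ be large for all intermediate fields of $F/k$, and let it contain the ramified primes that do not
divide $\fp$. Let $\tilde S$ be obtained from $S$ by adding the primes above $\fp$. By Lemmas
\ref{lem:prim} and \ref{lem:reg}, there is a set $Q$ of split ultraprimes of $k$ that is regular for $F/k$,
and such that some coefficient of $f_Q$ is a unit in the localisation $\Lambda_{(2)}$.

Consider the $(G\times\Gamma_N)$-extensions of $k$. Theorem \ref{thm:cnf}(b) gives a multilinear form
$\theta^G_Q$ with coefficients in $\Lambda_{(2)}[G]$. Let $\phi$ be attached to these extensions and to
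$\tilde S$. It determines a choice of $A$, for which we again pass to the limit. It also determines forms
$\tilde f_{M,Q}$ for the intermediate fields $M$. Let $\tilde\theta_{M,Q}$ be the form $\theta_Q$ of $M$,
multiplied by the Euler factors above $\fp$. By Theorem \ref{thm:mc}, and by comparing leading terms using
Proposition \ref{prop:f}(b) and Theorem \ref{thm:cnf}(c), we have
\begin{equation}\label{eq:uM}
\tilde\theta_{M,Q}=u_M\tilde f_{M,Q},\qquad u_M\in\Lambda^\times,\qquad
u_M(0)=c(M_\fp)\,A\bigl(\Ind_{\Gal(F/M)}^G\triv\bigr).
\end{equation}

Next, form the fibre of the localisation map from $[P\to P']$ to the full Galois cohomology of $\bZ_2(1)$
at the primes above $\fp$. It is represented by a square matrix over $\bZ_2[G\times\Gamma_N]$. The local
complexes are specialisations of a single perfect complex, namely the one for the universal unramified
twist of $F_\fp$. We fix a basis of the determinant of that complex, which is a local choice. Together with
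$\phi$, it normalises the determinant of the square matrix, up to units with constant term $1$. In the
limit we obtain a multilinear form $f^G_Q$ with coefficients in $\Lambda_{(2)}[G]$. At the trivial character
of $G$ this fibre is the Selmer complex of Proposition \ref{prop:f}(c), so there $f_Q^G$ is $f_Q$ up to a
unit. Hence some coefficient of $f^G_Q$ is a unit in the local ring $\Lambda_{(2)}[G]$.

Let $\chi$ run over the characters of $\Gal(M/k)$. By Theorem \ref{thm:cnf}(a), the quotient of
$\tilde\theta_{M,Q}$ by $\prod_\chi\chi(\theta^G_Q)$ is a non-zero local function of $t$. The quotient of
$\tilde f_{M,Q}$ by $\prod_\chi\chi(f^G_Q)$ is the determinant of the logarithm with respect to our basis
for the local complex. So it too is a non-zero local function of $t$, up to a unit with constant term $1$.
Applying (\ref{eq:uM}) to $k$ and to its quadratic extensions in $F$, we conclude that
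\[\theta^G_Q=\xi f^G_Q,\qquad\chi(\xi)=d_\chi u_\chi,\qquad u_\chi\in\Lambda^\times,\qquad
u_\chi(0)=A(\chi),\]
where the $d_\chi$ are local. Since $f_Q^G$ has a unit coefficient, $\xi$ lies in $\Lambda_{(2)}[G]$. It is
a unit of this ring, because its value at the trivial character is a unit by Theorem \ref{thm:mc}.

The extension $F'/k'$ gives an element $\xi'$ with the same $d_\chi$. So $\xi/\xi'$ lies in
$\Lambda_{(2)}[G]$, and all its character values lie in $\Lambda^\times$. Therefore it lies in
$\Lambda_{(2)}[G]\cap\Lambda[\frac12][G]=\Lambda[G]$. Setting $t=0$ gives an element of
$\bW[G]\cap\bQ_2[G]=\bZ_2[G]$ with character values $A(\chi)/A'(\chi)$, and it is a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:k0}]
Let $n=[k:k_0]$. Choose an extension $F''/k''$ with group $G$ such that $k''$ has degree $n$ over $k_0$ and
$F''$ is abelian over $\bQ$. The ETNC holds for it by \cite{BG} and \cite{Fla}. By weak approximation and
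Krasner's lemma, there are a field $k'$ of degree $n$ over $k_0$ and an extension $F'/k'$ with group $G$ such
that
\[F'_\fp\cong F_\fp,\qquad F'_{\fpb}\cong F''_{\fpb}.\]
The isomorphism $\bC\cong\bC_2$ is at our disposal, so Proposition \ref{prop:localglobal} holds for $\fpb$
as well as for $\fp$. It transports the ETNC first from $F''/k''$ to $F'/k'$, and then from $F'/k'$ to
$F/k$.
\end{proof}

\subsection{Arbitrary base fields}
We drop the convention that fields contain $k_0$. Each argument below involves finitely many fields. We
choose $A$ for one Galois extension of $\bQ$ that contains them all, and put $A_k(y)=A(\Ind y)$ for a
virtual permutation character $y$ of $G_k$.

For $a\in k^\times$, let $\chi_a$ be the character of $k(\sqrt a)/k$, and write $\langle a\rangle=1-\chi_a$.
Let $J_k^j$ be the ideal generated by the products of $j$ such elements, in the ring spanned by the
quadratic characters. Call $k$ \emph{admissible} if it contains an imaginary quadratic field in which $2$
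splits. By Theorem \ref{thm:k0} and Lemma \ref{lem:crit}, if $k$ is admissible, then
\begin{equation}\label{eq:adm}
A_k(y)\equiv1\pmod{2^j}\quad\text{ for all }y\in J_k^j.
\end{equation}

Let $d\equiv1\bmod8$ be an integer. Put $\eta_d=1+\chi_d$ if $d<0$, and $\eta_d=1-\chi_d$ if $d>0$. For
every number field $k$ we have
\begin{equation}\label{eq:weak}
A_k(y\eta_d)\equiv1\pmod{2^j}\quad\text{ for all }y\in J_k^j.
\end{equation}
For $d<0$ this is (\ref{eq:adm}) for $k(\sqrt d)$. The case $d>0$ follows from the identity
\begin{equation}\label{eq:sign}
\eta_d=\eta_{-7}-\chi_{-7}\eta_{-7d}.
\end{equation}
We need to gain one more power of $2$. To do so we use the following explicit form of the vanishing of
triple Massey products, which is well known; compare \cite{HW}.

\begin{lem}\label{lem:massey}
Let $k(\sqrt a,\sqrt d)/k$ be biquadratic, and let $b$ be a norm from both $k(\sqrt a)$ and $k(\sqrt d)$.
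Then there is $\alpha\in k(\sqrt a)$ that is a norm from $k(\sqrt a,\sqrt d)$, and whose norm to $k$ lies in
$bk^{\times2}$.
\end{lem}
\begin{proof}
Let $\alpha_0\in k(\sqrt a)$ and $\gamma\in k(\sqrt d)$ have norm $b$. After multiplying $\gamma$ by an
element of norm $1$, we may assume that $\Tr\alpha_0+\Tr\gamma\neq0$. The norm of $\alpha_0+\gamma$ to
$k(\sqrt a)$ is $(\Tr\alpha_0+\Tr\gamma)\alpha_0$.
\end{proof}

\begin{prop}\label{prop:descent}
Let $d\equiv1\bmod8$. Suppose that $k$ is totally imaginary, or that $d$ is a sum of two rational squares.
Then $A_k(y\eta_d)\equiv1\bmod2^{j+1}$ for all $j\geq0$ and $y\in J_k^j$.
\end{prop}
\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Fix $y_0\in J_k^{j-1}$. For a finite extension $K$ of
$k$ and $a\in K^\times$, let $\beta_K(a)$ be the class of $A_K(y_0\langle a\rangle\eta_d)$ in
$(1+2^j\bZ_2)/(1+2^{j+1}\bZ_2)\cong\{\pm1\}$. We have to show that $\beta_k$ is trivial.

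Since $\langle ab\rangle=\langle a\rangle+\langle b\rangle-\langle a\rangle\langle b\rangle$, the map
$\beta_K$ is a homomorphism by (\ref{eq:weak}). It is trivial if $K$ is admissible, by (\ref{eq:adm}),
because $\eta_d$ is $\langle d\rangle$ or $2-\langle d\rangle$. It is also trivial if $\sqrt d\in K$.
Moreover $\beta_K(d)=1$: we have $\langle d\rangle\eta_d=0$ if $d<0$, while if $d>0$ we have
$\langle d\rangle\eta_d=2\eta_d$ and can use the inductive hypothesis. So when computing $\beta_K(a)$, we
may assume that $K(\sqrt a,\sqrt d)/K$ is biquadratic.

Let $a,b\in K^\times$ be non-squares, and let $\alpha\in K(\sqrt a)$ have norm in $bK^{\times2}$. We claim
that there is $\alpha'\in K(\sqrt b)$ with
\begin{equation}\label{eq:flip}
\beta_K(a)\,\beta_K(b)=\beta_{K(\sqrt a)}(\alpha)\,\beta_{K(\sqrt b)}(\alpha').
\end{equation}
If $ab$ is a square, take $\alpha'=\alpha$. Otherwise the Galois closure of $K(\sqrt\alpha)$ is dihedral of
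degree $8$ over $K$. Its two-dimensional character is induced both from $\chi_\alpha$ and from a quadratic
character $\chi_{\alpha'}$ of $K(\sqrt b)$. This gives the Brauer--Kuroda relation
$\Ind\langle\alpha\rangle-\Ind\langle\alpha'\rangle=\langle b\rangle-\langle a\rangle$. Multiplying it by
$y_0\eta_d$ proves (\ref{eq:flip}).

\emph{The case that $k$ is totally imaginary.} By (\ref{eq:sign}) we may assume that $d<0$. Suppose first
that $a\in K^\times$ is the norm of some $\gamma\in K(\sqrt d)$. Then the conjugate of $\chi_\gamma$ is
$\chi_\gamma\chi_a$, so that $\Ind(\chi_\gamma\langle a\rangle)=0$. Hence
\[A_K(y_0\langle a\rangle\eta_d)=A_{K(\sqrt d)}(y_0\langle a\rangle\langle\gamma\rangle)\equiv1
\pmod{2^{j+1}}\]
by (\ref{eq:adm}). So $\beta_K$ is trivial on norms from $K(\sqrt d)$.

Now let $a\in k^\times$ be arbitrary. Let $m$ be a multiple of $8$ such that $a$ and $d$ are units, and $k$
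is unramified, away from $m$. Choose a prime $p\nmid m$ whose Frobenius in the Galois closure of
$k(\sqrt a,\sqrt d,\mu_m)$ over $\bQ$ is a complex conjugation, and put $b=-p$. Then $b$ is a square at the
primes dividing $m$. Since $k$ has no real place, $a$ and $d$ are squares at the primes of $k$ above $p$. By
Hasse's norm theorem, $b$ is a norm from both $k(\sqrt a)$ and $k(\sqrt d)$. Take $\alpha$ as in Lemma
\ref{lem:massey}. Then $\beta_k(b)=\beta_{k(\sqrt a)}(\alpha)=1$ by the previous paragraph, and
$k(\sqrt b)$ is admissible. So (\ref{eq:flip}) gives $\beta_k(a)=1$.

\emph{The case that $d$ is a sum of two squares.} Now $d>0$, and $-1$ is a norm from $K(\sqrt d)$. By the
first case, $\beta_K$ is trivial for totally imaginary $K$. We proceed in three steps, each of which is
proved for all $K$.

Suppose that $a$ is a totally negative norm from $K(\sqrt d)$. Then $d$ is a norm from the totally imaginary
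field $K(\sqrt a)$, and (\ref{eq:flip}) with $b=d$ gives $\beta_K(a)=1$. In particular $\beta_K(-1)=1$, and
so $\beta_K$ is also trivial on totally positive norms.

Suppose next that $a$ is any norm from $K(\sqrt d)$. Lemma \ref{lem:massey} applies with $b=d$. The
resulting $\alpha$ has totally positive norm. After multiplying it by a norm from $K(\sqrt d)$ to $K$ with
suitable signs, we may assume that $\alpha$ is totally positive. Then
$\beta_K(a)=\beta_{K(\sqrt a)}(\alpha)=1$, by (\ref{eq:flip}) and the previous step.

Finally, suppose that $a$ is totally positive and that $K$ has a real place. All real places split in
$K(\sqrt a,\sqrt d)$, so this field has an element whose norm $b$ to $K$ is totally negative. Let $\alpha$ be
its norm to $K(\sqrt a)$. Then $\beta_K(b)=\beta_{K(\sqrt a)}(\alpha)=1$ by the previous step, and
$K(\sqrt b)$ is totally imaginary. So (\ref{eq:flip}) gives $\beta_K(a)=1$. Every element of $K^\times$ is a
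totally positive element times a norm from $K(\sqrt d)$, and this finishes the proof.
\end{proof}

Theorem \ref{thm:any} is the case $F_0=k(\sqrt a)$ of the following statement.

\begin{thm}\label{thm:adjoin}
Let $F_0/k$ be a multiquadratic extension for which the ETNC holds, and let $d_1,\ldots,d_m$ be integers
congruent to $1$ modulo $8$. Suppose that $k$ is totally imaginary, or that each $d_i$ is a sum of two
squares. Then the ETNC holds for $F_0(\sqrt{d_1},\ldots,\sqrt{d_m})/k$.
\end{thm}
\begin{proof}
Extend a basis of the character group of $\Gal(F_0/k)$ by some of the $\chi_{d_i}$. By Lemma
\ref{lem:crit}, it suffices to check (\ref{eq:cong}) for the subsets of this basis, and we use induction on
their size. Subsets that contain no $\chi_{d_i}$ are covered by the hypothesis. Otherwise the product is
$y\langle d\rangle$, where $y\in J_k^j$ and $A_k(y)\equiv1\bmod2^j$. Since $\langle d\rangle$ is $\eta_d$ or
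$2-\eta_d$, Proposition \ref{prop:descent} gives $A_k(y\langle d\rangle)\equiv1\bmod2^{j+1}$.
\end{proof}

\section{Examples}\label{sec:ex}
We begin with the standard consequences of the ETNC.

\begin{cor}
Let $F/k$ be as in Theorem \ref{thm:any} or Theorem \ref{thm:k0}. Then the Rubin--Stark conjecture holds for
$F/k$ in every rank, as does the refined class number formula of Mazur--Rubin and Sano. Moreover, Chinburg's
invariant $\Omega(F/k,3)$ vanishes in the class group of $\bZ[G]$.
\end{cor}
\begin{proof}
The ETNC implies these statements by \cite{Bur07}, \cite{BKS} and \cite{Bur01}, respectively.
\end{proof}

When $X_F$ is free, the results can be stated without complexes. Part (a) below determines a unit lattice
within its genus. Part (b) shows that the sign of a regulator determines a class number modulo $4$.

\begin{cor}
Let $F/k$ be as in Theorem \ref{thm:any} or Theorem \ref{thm:k0}. Suppose that $S=\{v\}$, that $F/k$ is
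unramified at all places other than $v$, including the infinite ones, and that $F$ has a single prime above
$v$. Let $w_1,\ldots,w_r$ be places of $F$ above the $r$ infinite places of $k$.
\begin{enumerate}
\item[(a)] If $h_{S,T}(F)=1$, then $U_F$ is a free $\bZ[G]$-module.
\item[(b)] Let $F/k$ be biquadratic and let $h_{S,T}(F)$ be odd. Then there are $u_1,\ldots,u_r\in U_F$ that
generate a $\bZ[G]$-submodule $U'$ of odd index. For any such choice, let $\Delta$ be the determinant of the
matrix $(\log\|gu_i\|_{g'w_j})$, with rows and columns indexed by $G\times\{1,\ldots,r\}$ in the same order.
Let $t$ be the number of primes of $F$ above $T$. Then
\[h_{S,T}(F)\equiv(-1)^{t+1}\operatorname{sign}(\Delta)\,[U_F:U']\pmod4.\]
\end{enumerate}
\end{cor}
\begin{proof}
The module $X_F$ is free on the differences between the $w_j$ and the prime above $v$. In (a), the
Weil-\'etale complex is perfect over $\bZ[G]$, so $U_F$ is projective. The ETNC says that its determinant is
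free. Since $\bZ[G]$ is commutative of dimension one, $U_F$ is free.

In (b), the same argument shows that $\bZ_2\otimes U_F$ is free. We may therefore take $\phi=0$, with the two
given bases. For the regular character $\rho$ of $G$, the class number formula then gives
\[A(\rho)=\frac{\zeta^*_{S,T}(F)}{\Delta}=(-1)^{t+1}\operatorname{sign}(\Delta)\frac{h_{S,T}(F)}{[U_F:U']}.\]
The character $\rho$ differs from $(1-\chi_1)(1-\chi_2)$ by twice a character. So (\ref{eq:cong}) says that
$A(\rho)\equiv1\bmod4$.
\end{proof}

\begin{ex}
Let $k=\bQ(\alpha)$, where $\alpha^5-\alpha-1=0$. This field has one real place and two complex places, and
its Galois closure has group $S_5$. So no extension of $k$ is a CM field, or is abelian over $\bQ$ or over an
imaginary quadratic field. Theorem \ref{thm:any} gives the ETNC for $k(\sqrt a,\sqrt{17},\sqrt{41})/k$, for
every $a\in k^\times$. Theorem \ref{thm:k0} gives it for all multiquadratic extensions of $k(\sqrt{-7})$, for
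example for the wildly ramified extension generated by $\sqrt{-1}$, $\sqrt2$ and $\sqrt\alpha$. Our results
do not cover $k(\sqrt{-1},\sqrt\alpha)/k$.
\end{ex}

\end{document}
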